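\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}

\numberwithin{equation}{section}
\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathscr{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Proper holomorphic maps into Stein manifolds]
{Proper holomorphic maps into Stein manifolds with the density property
in every positive codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
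\subjclass[2020]{Primary 32E10, 32H35, 32Q56. Secondary 32E30, 32M17.}
\keywords{Oka principle, proper holomorphic map, Stein space, density property}

\begin{abstract}
Every continuous map from a reduced Stein space of dimension $d$ to a Stein manifold of
dimension at least $d+1$ with the density property or the volume density property is shown
to be homotopic to a proper holomorphic map. The bound $d+1$ is optimal and replaces the
known bound $2d$. The result follows from an Oka principle for proper maps, with
approximation and interpolation. The main step also gives proper holomorphic maps from
strongly pseudoconvex domains into arbitrary Stein manifolds of larger dimension.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

A Stein manifold $X$ has Varolin's {\em density property} \cite{Varolin} if every
holomorphic vector field on $X$ is a locally uniform limit of Lie combinations of complete
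ones. The {\em volume density property} is the same requirement within the class of fields
that preserve a given holomorphic volume form. Andrist, Forstneri\v c, Ritter and Wold
\cite{AFRW} showed that a Stein manifold of dimension $d$ embeds properly holomorphically,
in every homotopy class, into any such $X$ of dimension $n\ge 2d+1$. For $n=2d$ there are
proper holomorphic immersions, by Andrist and Wold \cite{AW} when $d=1$ and by
Forstneri\v c \cite{F2019} in general. These proofs depend on general position, and the
existence of proper holomorphic maps for all $d<n$ was left open in \cite{AFRW}.

Our main result covers this whole range and allows singular sources. Throughout, $X$ is
connected and $d\ge 1$.

\begin{theorem}
\label{th:main}
Let $X$ be an $n$-dimensional Stein manifold with the density property or the volume
density property, and let $S$ be a reduced Stein space of dimension $d<n$. Then every
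homotopy class of continuous maps $S\to X$ contains a proper holomorphic map.

More precisely, let $f\colon S\to X$ be continuous, holomorphic near a compact
$\cO(S)$-convex set $K$, and holomorphic and proper on a closed complex subvariety $S'$
with $2\dim S'<n$. Then $f$ is homotopic relative to $S'$ to a proper holomorphic map $F$
that is arbitrarily close to $f$ on $K$. When $S$ is a manifold, $F$ can be made an
immersion if $2d\le n$ and $f|_{S'}$ is an immersion, and an embedding if $2d<n$ and
$f|_{S'}$ is an embedding.
\end{theorem}

The sets $K$ and $S'$ may be empty. The last assertion is \cite[Theorem 1.1]{AFRW}, the
condition on $\dim S'$ being automatic when $2d<n$. None of the four inequalities in
Theorem \ref{th:main} can be relaxed; see Example \ref{ex:sharp}.

For $d<n<2d$ there are topological obstructions to interpolation by proper maps. The next
theorem says that there are no others, and it applies to a wider class of targets.
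A manifold $X$ is {\em Oka at infinity} if every compact subset lies in a compact set whose
complement is an Oka manifold (cf.\ \cite{F2023,Kusakabe}).

\begin{theorem}
\label{th:main2}
Let $X$ be an $n$-dimensional Stein manifold that is Oka at infinity, and let $L\subset X$
be a compact $\cO(X)$-convex set, possibly empty, such that $X\setminus L$ is Oka. Let $S$
be a reduced Stein space of dimension $d<n$, let $K\subset S$ be compact and
$\cO(S)$-convex, and let $S'\subset S$ be any closed complex subvariety. Suppose that
$f\colon S\to X$ is a proper continuous map such that
\begin{itemize}
\item[\rm (a)] $f$ is holomorphic near $K$, and $f|_{S'}$ is holomorphic;
\item[\rm (b)] $f(S\setminus\mathring K)\cap L=\emptyset$.
\end{itemize}
Then there is a homotopy $f_t$, proper as a map $S\times[0,1]\to X$, from $f_0=f$ to a
holomorphic map $f_1$. All $f_t$ satisfy {\rm (a)} and {\rm (b)}, agree with $f$ on $S'$,
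and are as close to $f$ on $K$ as we wish.
\end{theorem}

If $X$ has the density property, the hypotheses on $X$ and $L$ hold for every compact
$\cO(X)$-convex $L$, by a theorem of Kusakabe \cite[Theorem 1.2]{Kusakabe}. In
Lemma \ref{lem:complement} we obtain the same conclusion from the volume density property,
using the recent local characterization of Oka manifolds by An, Du, Guo, Wang and Xie
\cite{ADGWX}. That preprint is used nowhere else in the proofs.

Theorems \ref{th:main} and \ref{th:main2} rest on a method for pushing the boundary of a
holomorphic image to infinity. It works in every Stein manifold and also gives the
following result.

\begin{theorem}
\label{th:domain}
Let $D$ be a relatively compact, smoothly bounded, strongly pseudoconvex domain in a Stein
manifold of dimension $d$, and let $X$ be any Stein manifold of dimension $n>d$. Every
holomorphic map from a neighborhood of $\overline D$ to $X$ is a locally uniform limit on
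$D$ of proper holomorphic maps $D\to X$.
\end{theorem}

The closest earlier result is due to Drinovec Drnov\v sek and Forstneri\v c
\cite[Theorem 1.1]{DF}, who built on work of Dor \cite{Dor1993,Dor1995}. For Stein targets
it requires that $n\ge 2d$, or else that a strongly plurisubharmonic exhaustion of $X$ have
no critical points of index greater than $2(n-d)$ in the region through which the boundary
is pushed. For $X=\C^n$, proper maps from all Stein spaces of dimension $d<n$ go back to
Bishop \cite{Bishop} and Narasimhan \cite{Narasimhan}, and Forstneri\v c and Ritter
\cite{FR} constructed proper maps of Stein manifolds avoiding a convex set.

The torus $(\C^*)^{d+1}$ has the volume density property. Composing a proper holomorphic
map into it with $w\mapsto(\log|w_j|)_j$, we obtain the following corollary. The earlier
target, for Stein manifolds, was $\R^{2d}$ \cite[Corollary 3.5]{F2018}.

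\begin{corollary}
\label{cor:ph}
Every reduced Stein space of dimension $d$ admits a proper pluriharmonic map to $\R^{d+1}$.
\end{corollary}

The difficulty for $n<2d$ is that a boundary of real dimension $2d-1$ cannot be moved off
the core of a handle of index $n$ in $X$ by a small perturbation. We move the handle
instead, and we move it differently for each boundary point $z$ of the source. Gromov's
h-principle for totally real embeddings allows us to do so through strongly pseudoconvex
domains $\Omega_{z,t}$. The boundary is then pushed by sums of peak functions, which are so
well localized that continuous dependence of $\Omega_{z,t}$ on $z$ suffices. This is done
in \S\ref{sec:mainlemma}, and the theorems are deduced in \S\ref{sec:proof}.

Two other questions from \cite{AFRW} are not settled here. We do not obtain embeddings
(necessarily without approximation) in the dimension $[3d/2]+1$ of Eliashberg--Gromov and
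Sch\"urmann \cite{EG,Schurmann}. Nor do we treat all Stein Oka manifolds $X$, although our
proof of Theorem \ref{th:main} applies to all those that are Oka at infinity.

\begin{example}
\label{ex:sharp}
The dimension bounds above are sharp.
\begin{itemize}
\item The ball of $\C^n$ has no proper holomorphic map to an $n$-dimensional Oka manifold
$X$. Such a map would be a finite branched covering. Since bounded holomorphic functions on
$X$ are constant, every coordinate function of the ball would satisfy a monic equation with
constant coefficients.
\item Interpolation can fail when $2\dim S'=n$. Take $S=\C^3$, $S'=\C^2\times\{0\}$,
$X=(\C^*)^4$, and $f(z)=(e^{z_1},e^{iz_1},e^{z_2},e^{iz_2})$. Then $f|_{S'}$ is a proper
embedding, and $(\log|f_j|)_j$ maps $S'$ homeomorphically onto $\R^4$. A proper continuous
extension of $f|_{S'}$ to $S$ would give, on one-point compactifications, a retraction of
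the $6$-sphere onto the $4$-sphere.
\item A transverse double point of $f$ in $\mathring K$ (possible for $n\le 2d$) survives
approximation. So does a point where $df$ meets the set of matrices of corank one
transversely (possible for $n<2d$).
\item No pluriharmonic map $u\colon\C^d\to\R^d$ is proper. Otherwise $u=\re F$ for a
proper, hence surjective, holomorphic map $F\colon\C^d\to\C^d$, and
$u^{-1}(0)=F^{-1}(i\R^d)$ is not compact.
\end{itemize}
\end{example}

\section{The main lemma}
\label{sec:mainlemma}

In this section $X$ is an arbitrary Stein manifold of dimension $n$, and $S$ is a reduced
Stein space of dimension $d<n$. We regard $X$ as a closed submanifold of some $\C^m$ and fix
a holomorphic retraction $\pi$ of a neighborhood of $X$ onto $X$. Our goal is
Proposition \ref{prop:lifting}.

\begin{definition}
\label{def:section}
A compact set $A\subset S$ is a {\em convex section} if there are a proper injective
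holomorphic map $\psi\colon S\to\C^M$, a compact strongly convex domain
$\Gamma\subset\C^M$ with $\mathcal C^2$ boundary, and a constant $C$ such that
\begin{itemize}
\item[\rm (i)] $A=\psi^{-1}(\Gamma)$ and $bA=\psi^{-1}(b\Gamma)$;
\item[\rm (ii)] for $\delta>0$ and $0<\eta<1$, the part of $\psi(bA)$ in any ball of radius
$\delta$ can be covered by at most $C\eta^{1-2d}$ balls of radius $\eta\delta$.
\end{itemize}
\end{definition}

The space $S$ is exhausted by $\cO(S)$-convex sets of this kind. Indeed, $\psi$ exists by
\cite{Narasimhan}, and for $\Gamma$ we take a ball whose boundary contains no isolated point
of $\psi(S)$. The maximum principle gives (i), and shows that the compact real analytic set
$\psi(bA)$ has dimension at most $2d-1$. Such a set is a finite union of Lipschitz graphs
over subsets of planes of dimension at most $2d-1$ \cite{Kurdyka}, which gives (ii).
Also, by the embedding theorem of Forn\ae ss \cite{Fornaess}, the closure of a domain $D$ as
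in Theorem \ref{th:domain} is a convex section of a small Stein neighborhood. In this case
(ii) holds because $bD$ is a compact smooth manifold.

The first lemma is a variant of the peak function constructions in \cite{Dor1993,DF}. It is
also close to the quantitative transversality of Donaldson \cite{Donaldson} and Mohsen
\cite{Mohsen}. We give a short probabilistic proof. What matters is that $c$ does not depend
on $T$, $\cH$ or $N$.

\begin{lemma}
\label{lem:peak}
For every convex section $A$ there is a constant $c>0$ with the following property. Let
$T\subset bA$ be compact, let $\cH\subset T\times\C^m$ be a continuous complex vector
subbundle of rank $n-1$, and let $S'\subset S$ be a closed complex subvariety disjoint from
$T$. Then there are holomorphic maps $G_N\colon S\to\C^m$, $N\in\N$, such that
\begin{itemize}
\item[\rm (i)] $|G_N|\le 1$ on $A$ and $|G_N|\ge c$ on $T$;
\item[\rm (ii)] for any sequence $z_N\in A$, all limit points of $(z_N,G_N(z_N))$ lie in
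$\cH\cup(A\times\{0\})$;
\item[\rm (iii)] if $P_z(v)$ is a polynomial in $v\in\C^m$ without constant term, whose
coefficients are continuous functions of $z\in A$, then there are $u_N\in\cO(S)$ vanishing
on $S'$ such that $u_N(z)-P_z(G_N(z))\to 0$ uniformly on $A$.
\end{itemize}
\end{lemma}

\begin{proof}
We identify points of $S$ with their images in $\C^M$. All constants depend only on $A$,
$\psi$, $\Gamma$ and $n$. Let $\nu(a)$ be the outer unit normal to $\Gamma$ at
$a\in b\Gamma$. It is a Lipschitz function of $a$, and there are $\kappa,\kappa'>0$ with
\begin{align*}
\re\langle z-a,\nu(a)\rangle&\le-\kappa|z-a|^2 \qquad (z\in\Gamma),\\
\re\langle z-a,\nu(a)\rangle&\ge-\kappa'|z-a|^2 \qquad (z\in b\Gamma).
\end{align*}
Put $\delta=N^{-1/2}$, choose a maximal $\delta$-separated set $\{a_j\}$ in $T$, and let
\[
p_j(z)=\exp\bigl(N\langle z-a_j,\nu(a_j)\rangle\bigr),\qquad
T_j=\{z\in T: |z-a_j|\le\delta\}.
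\]
The sets $T_j$ cover $T$, and $|p_j|\ge e^{-\kappa'}$ on $T_j$. A ball of radius $R\delta$
contains at most $(2R+1)^{2M}$ of the points $a_j$. Hence
\begin{equation}
\label{eq:tail}
\sum_{j:\ |a_j-z|\ge R\delta}|p_j(z)|\le C_0e^{-\kappa R^2/2}\qquad (z\in A,\ R\ge 0).
\end{equation}

Let $v_j$ be independent random vectors, with $v_j$ uniformly distributed in the unit ball
of $\cH_{a_j}$. For a large number $R$, to be fixed below, put $\eta=R^{-2M-1}$ and
\[
g_i=\sum_{j:\ |a_j-a_i|\le R\delta}v_j\,p_j/p_i .
\]
We have
$p_j(z)/p_i(z)=p_j(a_i)\exp\bigl(N\langle z-a_i,\nu(a_j)-\nu(a_i)\rangle\bigr)$.
If $|a_j-a_i|=r\delta$, the gradient of this function on the ball $|z-a_i|\le 2\delta$ is
bounded by $C\delta^{-1}re^{-\kappa r^2+Cr}$. Summing over $j$, we see that $g_i$ is
Lipschitz on that ball with constant $C_1/\delta$, where $C_1$ is independent of $R$.

Let $\mathcal B_i$ be the event that $\min_{T_i}|g_i|<\eta$. Cover $T_i$ by at most
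$C\eta^{1-2d}$ balls of radius $\eta\delta$ that meet it. If $\mathcal B_i$ occurs, then
$|g_i(w)|<(1+C_1)\eta$ at the center $w$ of one of them. For fixed $w$, the vector $g_i(w)$
is the sum of $v_i$ and a vector independent of $v_i$. So this inequality has probability at
most $((1+C_1)\eta)^{2n-2}$. As $n>d$, we get
\[
\operatorname{Prob}(\mathcal B_i)\le C_2\,\eta^{2n-2d-1}\le C_2\,\eta .
\]
The event $\mathcal B_i$ is independent of the family of all $\mathcal B_j$ with
$|a_j-a_i|>2R\delta$, and at most $(4R+1)^{2M}$ events lie outside that family. By the
Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}, if
$e\,C_2\,\eta\,(4R+1)^{2M}\le 1$, then with positive probability no $\mathcal B_i$ occurs.
Fix $R$ so large that this inequality holds and
$C_0e^{-\kappa(R-1)^2/2}\le e^{-\kappa'}\eta/2$. Choose vectors $v_j$ for which no
$\mathcal B_i$ occurs, and set
\[
G_N=C_0^{-1}\sum_j v_jp_j .
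\]
Then \eqref{eq:tail} gives (i) with $c=e^{-\kappa'}\eta/(2C_0)$.

By \eqref{eq:tail}, the terms with $|a_j-z|\ge N^{-1/4}$ contribute $o(1)$ to $G_N(z)$,
uniformly on $A$. Together with the continuity of $\cH$, this gives (ii).

It suffices to prove (iii) for a monomial. Then $P_z(G_N(z))=b(z)\sum_j p_j(z)h_j(z)$,
where $b$ is continuous and the $h_j\in\cO(S)$ are bounded on $A$ uniformly in $j$ and $N$.
Choose finitely many $\omega_l\in\cO(S)$ that vanish on $S'$ and have no common zero on $T$,
and continuous functions $b_l$ on $A$ with $b=\sum_l b_l\omega_l$ on $T$. Put
$u_N=\sum_{j,l}b_l(a_j)\,\omega_l\,p_jh_j$. The function
$b(z)-\sum_l b_l(a)\omega_l(z)$ is uniformly continuous on $A\times T$ and vanishes for
$z=a$. So (iii) follows from \eqref{eq:tail}.
\end{proof}

For the rest of the section we fix a convex section $A$, a compact set
$K\subset\mathring A$, a closed complex subvariety $S'\subset S$, a compact set
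$L\subset X$, a number $\epsilon>0$, and a continuous map $f\colon A\cup S'\to X$.

\begin{definition}
\label{def:admissible}
A homotopy of continuous maps $f_t\colon A\to X$, $t\in[0,1]$, with $f_0=f|_A$ is
{\em admissible} if
\begin{itemize}
\item[\rm (a)] every $f_t$ is holomorphic near $K$, and $|f_t-f|<\epsilon$ on $K$;
\item[\rm (b)] every $f_t$ agrees with $f$ on $A\cap S'$ and maps $A\setminus\mathring K$
into $X\setminus L$;
\item[\rm (c)] $f_1$ extends holomorphically to a neighborhood $W$ of $A$, with $f_1=f$ on
$W\cap S'$.
\end{itemize}
A set $\Lambda\subset X$ is {\em avoidable} if some admissible homotopy satisfies
$f_t(bA)\cap\Lambda=\emptyset$ for all $t\in[0,1]$.
\end{definition}

By a {\em pseudoconvex family} we mean a family of compact, smoothly bounded, strongly
pseudoconvex domains
\[
\Omega_{z,s}=\{x\in X:\rho_{z,s}(x)\le 0\},\qquad z\in bA,\ s\in[0,1],
\]
which need not be connected. Here $0$ is a regular value of $\rho_{z,s}$, we have
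$\rho_{z,s}=1$ outside a fixed compact set, and $\rho_{z,s}(x)$ is smooth in $(s,x)$ with
all derivatives continuous in $(z,s,x)$. No monotonicity in $s$ is assumed.

\begin{lemma}
\label{lem:main}
Let $\Omega_{z,s}$ be a pseudoconvex family such that $L\subset\mathring\Omega_{z,s}$ for
all $(z,s)$, and such that $\Omega_{z,0}=\Lambda$ does not depend on $z$. Suppose that an
admissible homotopy satisfies $f_t(z)\notin\Omega_{z,t}$ for all $z\in bA$ and $t\in[0,1]$.
Then $\Lambda$ is avoidable.
\end{lemma}

\begin{proof}
Choose $0<\eta<1$ so small that the following hold for all $(z,s)$. On
$\{|\rho_{z,s}|\le\eta\}$ the differential of $\rho_{z,s}$ does not vanish and the Levi
form is positive on $\ker\partial\rho_{z,s}$. Moreover $\rho_{z,s}<-\eta$ on $L$, and
\begin{equation}
\label{eq:Sprime}
\rho_{z,s}(f(z))>\eta\qquad\text{if } z\in bA\cap S'.
\end{equation}
The last condition can be met because $f(z)=f_s(z)$ for such $z$.

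Let $|\rho_{z,s}(x)|\le\eta$, and write $\tilde\rho=\rho_{z,s}\circ\pi$. Let $\xi\in\C^m$ be
the shortest vector with $\partial\tilde\rho_x(\xi)=1$, and put
\[
Q_{z,s,x}(v)=-\frac12\sum_{j,k}
\frac{\partial^2\tilde\rho}{\partial x_j\partial x_k}(x)\,v_jv_k\cdot\xi ,
\]
where the derivatives are holomorphic ones. For
$v\in\ker\partial\rho_{z,s}(x)\subset T_xX$, the Taylor expansion of
$\tilde\rho(x+v+Q_{z,s,x}(v))$ to second order consists of the constant term and the Levi
form. By compactness there are $\lambda,\delta>0$, independent of $(z,s,x)$, such that
\begin{equation}
\label{eq:Levi}
\rho_{z,s}\bigl(\pi(x+v+Q_{z,s,x}(v))\bigr)\ge\rho_{z,s}(x)+\lambda|v|^2
\end{equation}
for all such $v$ with $|v|\le\delta$. With $c$ from Lemma \ref{lem:peak}, set
$\mu=\frac12\min\{\eta,\lambda c^2\delta^2\}$.

\smallskip
\noindent{\em Step 1: a push of fixed size.}
Fix $s$. Let $g$ be a map with the properties required of $f_1$ in
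Definition \ref{def:admissible}, and with $\rho_{z,s}(g(z))>0$ on $bA$. We claim that $g$
can be deformed, through maps of the same kind, to a map $g'$ with $\rho_{z,s}(g'(z))>\mu$ on
$bA$.

The set $T=\{z\in bA:\rho_{z,s}(g(z))\le\eta\}$ misses $S'$ by \eqref{eq:Sprime}. For
$z\in T$ put $\cH_z=\ker\partial\rho_{z,s}(g(z))$ and $Q_z=Q_{z,s,g(z)}$, and extend the
coefficients of $Q_z$ continuously to $A$. Lemma \ref{lem:peak} provides $G_N$, and also
holomorphic maps $u_N,w_N\colon S\to\C^m$ vanishing on $S'$ such that
$u_N-\delta G_N\to0$ and $w_N-Q_z(\delta G_N)\to0$ uniformly on $A$. Consider
\[
g_{N,t}=\pi(g+tu_N+t^2w_N),\qquad t\in[0,1].
\]
By Lemma \ref{lem:peak}(ii), these maps are defined and holomorphic near $A$ for large $N$.
They agree with $g$ on $S'$ and converge to $g$ on $K$, uniformly in $t$.

Suppose that $z_N\to z$ in $A$ along a subsequence, and let $t_N\in[0,1]$. Every limit point
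$y$ of $g_{N,t_N}(z_N)$ is either $g(z)$ or of the form
\[
y=\pi\bigl(g(z)+v+Q_z(v)\bigr),\qquad z\in T,\ v\in\cH_z,\ |v|\le\delta .
\]
If $z\in bA$, then \eqref{eq:Levi} gives $\rho_{z,s}(y)\ge\rho_{z,s}(g(z))>0$. In
particular, $y\notin L$ whenever $z\notin\mathring K$. By compactness, for large $N$ all
$g_{N,t}$ are of the required kind.

Now let $t_N=1$ and $z_N\in bA$. Along a subsequence with $z_N\notin T$ we have
$\rho_{z,s}(y)\ge\rho_{z,s}(g(z))\ge\eta$. Along a subsequence with $z_N\in T$ we have
$|v|\ge c\delta$, so $\rho_{z,s}(y)\ge\lambda c^2\delta^2$. In both cases
$\rho_{z,s}(y)\ge2\mu$. Thus $g'=g_{N,1}$ proves the claim for large $N$.

\smallskip
\noindent{\em Step 2: returning to $s=0$.}
There is $\Delta>0$ such that $|\rho_{z,s}-\rho_{z,s'}|<\mu$ on $X$ for all $z$ whenever
$|s-s'|\le\Delta$. Start from $g=f_1$ and $s=1$. We alternately apply Step 1 with $s$ fixed,
and decrease $s$ by up to $\Delta$ with the map fixed. After finitely many steps we reach
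$s=0$. This prolongs $f_t$ to an admissible homotopy parametrized by $[0,2]$. It also gives
a continuous function $s(t)$, with $s(t)=t$ on $[0,1]$ and $s(2)=0$, such that
\[
f_t(z)\notin\Omega_{z,s(t)}\qquad(z\in bA,\ t\in[0,2]).
\]

\smallskip
\noindent{\em Step 3: correcting the intermediate maps.}
Fix a Riemannian metric on $X$ and a smooth function $\chi$ supported in $(-\eta,\eta)$ and
equal to $1$ near $0$. Integrating in $s$ the vector field
\[
-\chi(\rho_{z,s})\,(\partial_s\rho_{z,s})\,\nabla\rho_{z,s}/|\nabla\rho_{z,s}|^2
\]
gives diffeomorphisms $\theta_{z,s}$ of $X$, continuous in $(z,s)$, with $\theta_{z,0}=\Id$
and $\theta_{z,s}(\Lambda)=\Omega_{z,s}$. By \eqref{eq:Sprime} they fix $f(z)$ when
$z\in S'$. The formula
\[
(z,t)\longmapsto\theta_{z,(1-u)s(t)}\circ\theta_{z,s(t)}^{-1}\bigl(f_t(z)\bigr),
\qquad u\in[0,1],
\]
deforms the restriction of our homotopy to $bA\times[0,2]$, within $X\setminus L$, to a map
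into $X\setminus\Lambda$. This deformation is stationary for $t\in\{0,2\}$ and for
$z\in S'$. By Borsuk's homotopy extension theorem for maps into the manifold $X\setminus L$,
it extends to $(A\setminus\mathring K)\times[0,2]$ so as to be stationary for
$t\in\{0,2\}$, on $S'$, and near $K$. At $u=1$ we obtain an admissible homotopy whose
boundary values miss $\Lambda$.
\end{proof}

We record the {\em noncritical case} of the lemma. Let $\sigma$ be a smooth strongly
plurisubharmonic function on an open subset of $X$, with no critical values in $[a,b]$.
Suppose that $L\subset\{\sigma<a\}$, and that $\{\sigma\le b\}$ is compact and misses
$f(bA)$. Then
\begin{equation}
\label{eq:noncritical}
\{\sigma\le a\}\ \text{is avoidable}\quad\Longrightarrow\quad
\{\sigma\le b\}\ \text{is avoidable}.
\end{equation}
To see this, make the given homotopy stationary for $t\le1/2$, and let $\Omega_{z,t}$ shrink
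through the sublevel sets from $\{\sigma\le b\}$ to $\{\sigma\le a\}$ during that time.

To pass a critical point we use Gromov's h-principle for totally real embeddings in its
relative, parametric and $\mathcal C^0$-dense form (see \cite[\S2.4.5]{Gromov} and
\cite[\S19.4]{EM}). It says the following. Let $\theta_p\colon E\to X$ be a continuous
family of smooth embeddings of a compact manifold, with $p$ in a compact polyhedron.
Suppose that the differentials $d\theta_p$ can be deformed, continuously in $p$ and through
real bundle monomorphisms covering $\theta_p$, to monomorphisms with totally real image.
Then the family $\theta_p$ can be approximated uniformly by continuous families of totally
real embeddings. If the deformation is stationary near a closed subset of $E$, and for $p$
near a closed set of parameters, then the embeddings can be left unchanged on those sets.

\begin{proposition}
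\label{prop:lifting}
Assume that $L\subset L'$ are compact $\cO(X)$-convex sets and that
$f(bA)\cap L'=\emptyset$. If an admissible homotopy exists, then $L'$ is avoidable.
\end{proposition}

\begin{proof}
The boundary values of the given homotopy form a compact set disjoint from $L$. Choose a
smooth strongly plurisubharmonic exhaustion of $X$ that is positive on this set and negative
on $L$. Add to it a large multiple of a smooth nonnegative plurisubharmonic function that
vanishes on $L'$ and is positive on $f(bA)$. We obtain an exhaustion $\sigma$ and a number
$b>0$ such that $\{\sigma\le0\}$ is avoidable and
\[
L\subset\{\sigma<0\},\qquad L'\subset\{\sigma<b\},\qquad f(bA)\subset\{\sigma>b\}.
\]
After a small perturbation (see \cite[\S3.10]{Fbook}), $0$ and $b$ are regular values,
distinct critical points lie on distinct levels, and each critical point $p$ is the center
of a holomorphic chart $U$, with coordinates $x_j+iy_j$, in which
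\[
\sigma=\sigma(p)+q-|x'|^2,\qquad q=\sum_{j=1}^n\lambda_jy_j^2+\sum_{j>k}x_j^2 .
\]
Here $0\le k\le n$, $x'=(x_1,\dots,x_k)$, all $\lambda_j$ are positive, and $\lambda_j>1$
for $j\le k$.

We show that $\{\sigma\le b\}$ is avoidable. In view of \eqref{eq:noncritical}, it is enough
to pass one critical point $p$ with $0<\sigma(p)<b$. Subtract a constant so that
$\sigma(p)=0$. We assume that $\{\sigma\le-\alpha\}$ is avoidable for every $\alpha>0$, and
we must prove that $\{\sigma\le\beta\}$ is avoidable for some $\beta>0$.

\smallskip
\noindent{\em Step 1: a thin handle.}
We use the standard modification of $\sigma$ from \cite[\S3.11]{Fbook}. Take $\beta>0$ so
small that $0$ is the only critical value in $[-3\beta,3\beta]$, that $\sigma<-3\beta$ on
$L$ and $\sigma>3\beta$ on $f(bA)$, and that $\{|x'|^2\le\beta,\ q\le4\beta\}$ is a compact
subset of $U$. Since $\int_0^\beta dt/t=\infty$, there are a number $0<\alpha<\beta/4$ and a
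smooth concave function $\phi$ on $[0,\infty)$ such that
\[
\phi(t)=t\ \ (t\le4\alpha),\qquad \phi'(t)=0\ \ (t\ge\beta),\qquad
-2t\phi''(t)<\lambda_j-1\ \ (j\le k).
\]
On $\{\sigma<3\beta\}$ define $\tau=\sigma+\phi(|x'|^2)$ in $U$ and
$\tau=\sigma+\phi(\beta)$ elsewhere. Then $\tau$ is smooth and
$\sigma\le\tau\le\sigma+\beta$. The bound on $\phi''$, together with $\phi'\ge0$, makes
$\tau$ strongly plurisubharmonic. Its critical points in $U$ lie in $\{q=0\}$, where
$\tau\le0$, so $\tau$ has no positive critical values. Also $\tau<0$ on $L$, and
\[
\{\sigma\le\beta\}\subset\{\tau\le2\beta\}\subset\{\sigma\le2\beta\}.
\]
By \eqref{eq:noncritical} applied to $\tau$, it suffices to show that $\{\tau\le r\}$ is
avoidable for one small $r>0$.

Let $E_a=\{q=0,\ |x'|^2\le a\}\subset U$, a totally real $k$-disc, and put $E=E_{4\alpha}$.
Choose a Riemannian metric on $X$ that has constant coefficients near $E$, and for which $q$
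is the squared distance to $\{q=0\}$ there. Since $\tau=q$ where $|x'|^2\le4\alpha$, the
domain $\{\tau\le r\}$ is the union of the normal tube of radius $\sqrt r$ over
$E_{3\alpha}$ and the set
\[
B_r=\{\tau\le r\}\setminus\{x\in U:|x'|^2<3\alpha\}\ \subset\ \{\sigma\le r-3\alpha\}.
\]
Note that $L$ lies in the interior of $B_r$.

\smallskip
\noindent{\em Step 2: moving the core.}
Choose an admissible homotopy $f_t$, stationary for $t\le1/2$, whose boundary values lie in
$\{\sigma>-\alpha\}$. There is a continuous family of diffeomorphisms $\theta_{z,t}$ of $X$,
with $z\in bA$ and $t\in[0,1]$, that equal the identity on $\{\sigma\le-\alpha\}$ and for
$t\le1/2$, and satisfy $\theta_{z,t}(f(z))=f_t(z)$. To construct it, subdivide $[0,1]$
finely and compose diffeomorphisms with small support, each moving a point to a nearby point
and depending continuously on the two points. As $f(z)\notin E$, we have
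\begin{equation}
\label{eq:miss}
f_t(z)\notin\theta_{z,t}(E),\qquad
\theta_{z,t}(E_{2\alpha})\subset\{\sigma>-5\alpha/2\}.
\end{equation}
These conditions are open. Retaining them, but not the equation for $\theta_{z,t}(f(z))$, we
make the family smooth in $t$. It remains the identity on $\{\sigma\le-\alpha\}$ and for
$t$ near $0$.

Fix a complex linear connection on $TX$. For $x\in E$ and $0\le u\le t$, compose
$d\theta_{z,u}|_{T_xE}$ with parallel transport along the path $\theta_{z,\cdot}(x)$ from
time $u$ to time $t$. As $u$ decreases from $t$ to $0$, this deforms $d\theta_{z,t}|_{TE}$
through monomorphisms to one with totally real image. The deformation is stationary on
$E\setminus E_\alpha$ and for $t$ near $0$. The h-principle therefore gives totally real
embeddings $\iota_{z,t}\colon E\to X$ that equal the inclusion on $E\setminus E_{2\alpha}$
and for $t$ near $0$, and that satisfy \eqref{eq:miss} in place of $\theta_{z,t}$. After
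smoothing, they are smooth in $(t,x)$ with all derivatives continuous in $(z,t,x)$.

\smallskip
\noindent{\em Step 3: moving the handle.}
Let $\Omega_{z,t}$ be the union of $B_r$ and the normal tube of radius $\sqrt r$ over
$\iota_{z,t}(E_{3\alpha})$. By compactness, the following statements hold for all $(z,t)$
once $r$ is small.

The tube is embedded. Its part over $E_{3\alpha}\setminus E_{2\alpha}$ is the original one,
and its part over $\iota_{z,t}(E_{2\alpha})$ misses $B_r$ by \eqref{eq:miss}. Hence
$\Omega_{z,t}$ is smoothly bounded. It is strongly pseudoconvex, because the squared
distance to a totally real submanifold, in any Riemannian metric, is strongly
plurisubharmonic near that submanifold. Using truncated signed distances as defining
functions, we see that the $\Omega_{z,t}$ form a pseudoconvex family. They contain $L$ in
their interiors, and $\Omega_{z,0}=\{\tau\le r\}$. Finally, $f_t(z)$ lies outside the tube
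by \eqref{eq:miss}, and outside $B_r$ because $\sigma(f_t(z))>-\alpha$. By
Lemma \ref{lem:main}, $\{\tau\le r\}$ is avoidable.
\end{proof}

\section{Proof of Theorems \ref{th:main}, \ref{th:main2} and \ref{th:domain}}
\label{sec:proof}

We alternate Proposition \ref{prop:lifting} with the following form of the Oka principle,
due to Forstneri\v c \cite[Theorem 1.3]{F2023}.

\begin{theorem}
\label{th:Oka}
Let $K$ be a compact $\cO(S)$-convex set and $S'$ a closed complex subvariety in a reduced
Stein space $S$, and let $Y$ be an Oka domain in a complex manifold $X$. Suppose that
$f\colon S\to X$ is continuous, holomorphic near $K$ and on $S'$, and maps
$S\setminus\mathring K$ into $Y$. Then $f$ is homotopic to a holomorphic map through maps
that have the same properties, agree with $f$ on $S'$, and are arbitrarily close to $f$ on
$K$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main2}]
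Choose compact sets
\[
L=L_0=\Lambda_0\subset L_1\subset\Lambda_1\subset L_2\subset\Lambda_2\subset\cdots
\]
whose interiors exhaust $X$, such that $L_j$ is $\cO(X)$-convex and $X\setminus\Lambda_j$ is
Oka. Put $A_0=K$ and $f_0=f$. We construct $\cO(S)$-convex convex sections
$A_1,A_2,\dots$ exhausting $S$, with $A_j\subset\mathring A_{j+1}$, and a homotopy
$f_t\colon S\to X$, $t\in[0,\infty)$, fixed on $S'$, such that for every $j\ge0$:
\begin{itemize}
\item[\rm (1)] $f_j$ is holomorphic near $A_j$, and
$f_j(S\setminus\mathring A_j)\cap\Lambda_j=\emptyset$;
\item[\rm (2)] for $t\in[j,j+1]$ the map $f_t$ is holomorphic near $A_j$, we have
$|f_t-f_j|<\epsilon_j$ on $A_j$, and $f_t(S\setminus\mathring A_j)\cap L_j=\emptyset$;
\item[\rm (3)] the maps $f_t$ with $t\le j$ agree with $f$ outside one compact set.
\end{itemize}
Here $\epsilon_j>0$ can be prescribed once $f_j$ is known.

Suppose that the construction has reached $f_j$. This map is proper by (3), so we can choose
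$A_{j+1}$ so large that $f_j(S\setminus\mathring A_{j+1})$ misses $L_{j+2}$. Apply
Theorem \ref{th:Oka} to $f_j$, with the compact set $A_j$ and $Y=X\setminus\Lambda_j$. The
restriction of the resulting homotopy to $A_{j+1}$ is admissible for the data
\[
(A,K,L,\epsilon,f)=(A_{j+1},A_j,L_j,\epsilon_j,f_j).
\]
By Proposition \ref{prop:lifting} there is an admissible homotopy $g_t$ on $A_{j+1}$ whose
boundary values miss $L_{j+2}$. Extend it continuously to a relatively compact neighborhood
$W$ of $A_{j+1}$, so that $g_0=f_j$, $g_1$ is holomorphic, and $g_t=f$ on $W\cap S'$. If $W$
is small, then $g_t(W\setminus\mathring A_{j+1})$ misses $L_{j+2}$ for all $t$. Take a
continuous function $\chi\colon S\to[0,1]$ supported in $W$ and equal to $1$ near $A_{j+1}$.
Put $f_{j+t}(z)=g_{\chi(z)t}(z)$ on $W$ and $f_{j+t}=f_j$ elsewhere. Since
$\Lambda_{j+1}\subset L_{j+2}$, this completes the inductive step.

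Choose the $\epsilon_j$ with small sum, and so that $\sum_{i>j}\epsilon_i$ is less than the
distance from $f_{j+1}(A_{j+1}\setminus\mathring A_j)$ to $L_j$. As $t\to\infty$, the maps
$f_t$ converge locally uniformly to a holomorphic map $f_\infty\colon S\to X$. Moreover
$f_t(A_{j+1}\setminus\mathring A_j)$ misses $L_j$ for $j\le t\le\infty$. Together with (2),
this gives
\[
f_t(S\setminus\mathring A_j)\cap L_j=\emptyset\qquad(j\le t\le\infty).
\]
This and (3) show that the homotopy is proper on $S\times[0,\infty]$. The case $j=0$ is
condition (b). It remains to reparametrize $[0,\infty]$ by $[0,1]$.
\end{proof}

Two lemmas reduce Theorem \ref{th:main} to Theorem \ref{th:main2}. For the density property
the first one is \cite[Theorem 1.2]{Kusakabe}; for complements in $(\C^*)^n$ see
\cite{DGWX}.

\begin{lemma}
\label{lem:complement}
Let $X$ be a Stein manifold of dimension $n\ge2$ with the density property or the volume
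density property. Then $X\setminus L$ is Oka for every compact $\cO(X)$-convex set $L$.
\end{lemma}

\begin{proof}
We treat the volume density property, with volume form $\omega$. Let $\D$ be the unit disc.
By \cite[Theorem 1.3]{ADGWX}, an $n$-dimensional manifold $Y$ is Oka if for every $x\in Y$
there are a neighborhood $V$ of $x$, a number $r>0$, radii $R_\nu\to\infty$, and holomorphic
maps
\[
h_{j,\nu}\colon V\times R_\nu\D\to Y,\qquad h_{j,\nu}(y,0)=y\qquad(j=1,\dots,n),
\]
that converge locally uniformly on $V\times r\D$ to maps $h_j$ for which the vectors
$\partial_th_j(x,0)$ form a basis of $T_xY$.

Let $x\in Y=X\setminus L$, and let $L_1$ be a compact $\cO(X)$-convex neighborhood of $L$
with $x\notin L_1$. Take coordinates $w$ centered at $x$ with
$\omega=dw_1\wedge\dots\wedge dw_n$. For small $r$, the coordinate ball $B=\{|w|\le r\}$
misses $L_1$, and the union of $L_1$ with any compact convex subset of $B$ is
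$\cO(X)$-convex. Let $e_1,\dots,e_n$ be the coordinate vectors.

Fix $j$, an index $i\ne j$, and $\nu\in\N$. Consider the isotopy, with parameter
$s\in[0,1]$, that is the identity near $L_1$ and, near the disc $r\overline\D e_j$,
multiplies $w_j$ by $\nu^{-s}$ and $w_i$ by $\nu^s$. It preserves $\omega$ and moves
$L_1\cup r\overline\D e_j$ through $\cO(X)$-convex sets. The contraction of its generator
with $\omega$ is exact, being zero near $L_1$ and closed near a disc. By the volume
preserving Anders\'en--Lempert theorem, used as in the proof of \cite[Lemma 2.2]{AFRW}, the
time-one map is a uniform limit of automorphisms of $X$ near $L_1\cup r\overline\D e_j$. For
a sufficiently close approximation $\Psi$, the disc
\[
\ell_{j,\nu}(t)=\Psi^{-1}(te_j/\nu),\qquad |t|<\nu r,
\]
misses $L_1$ and is within $1/\nu$ of $te_j$ for $|t|<r$.

There are $n$ complete holomorphic vector fields spanning $T_xX$ (see the proof of
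\cite[Theorem 8.1]{FK}). Let $\Phi_\zeta$, $\zeta\in\C^n$, be the composition of their
flows. For small $\zeta$ we have $\Phi_\zeta^{-1}(L)\subset L_1$. The implicit function
theorem gives a holomorphic map $\zeta(x',y)$ near $(x,x)$ with $\zeta(x,x)=0$ and
$\Phi_{\zeta(x',y)}(x')=y$. For a small neighborhood $V$ of $x$ and large $\nu$, the maps
\[
h_{j,\nu}(y,t)=\Phi_{\zeta(\ell_{j,\nu}(0),y)}\bigl(\ell_{j,\nu}(t)\bigr)
\]
take values in $Y$ and satisfy the criterion, with $h_j(x,t)=te_j$.
\end{proof}

For the second lemma, let $X$ be any Stein manifold of dimension $n$, and let $\sigma$ be a
strongly plurisubharmonic Morse exhaustion of $X$. Put $L_0=\emptyset$ and
$L_j=\{\sigma\le c_j\}$ for $j\ge1$, where $c_j$ are regular values increasing to infinity.

\begin{lemma}
\label{lem:topology}
Let $S$ be a reduced Stein space of dimension $d<n$. Let $f\colon S\to X$ be continuous, and
proper on a closed complex subvariety $S'$ with $2\dim S'<n$.
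\begin{itemize}
\item[\rm (i)] There is a homotopy $h\colon S\times[0,\infty)\to X$, starting at $f$ and
proper on $S'\times[0,\infty)$, such that $h(S\times[j,\infty))\cap L_j=\emptyset$ for all
$j$.
\item[\rm (ii)] The map $f$ is homotopic to a proper map relative to $S'$ and to any given
compact set.
\end{itemize}
\end{lemma}

\begin{proof}
The critical points of $-\sigma$ have index at least $n$, so the pair
$(X\setminus L_j,X\setminus L_{j+1})$ is $(n-1)$-connected. Suppose that $h(\cdot,j)$ maps
$S$ into $X\setminus L_j$ and is proper on $S'$. Since $S'$ is a polyhedron of real
dimension less than $n$, a compactly supported homotopy in $X\setminus L_j$ takes its image
off $L_{j+1}$. Extend this homotopy to $S$, with values in $X\setminus L_j$. By Hamm's
theorem \cite{Hamm}, $S$ is obtained from $S'$, up to homotopy, by attaching cells of
dimension at most $d<n$. So a further homotopy in $X\setminus L_j$, fixed on $S'$, takes the
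whole image off $L_{j+1}$. This defines $h$ for $t\in[j,j+1]$ and proves (i).

Let $\tau\ge0$ be a continuous exhaustion of $S$ that vanishes on the given compact set. The
continuous function $z\mapsto\min_{0\le t\le\tau(z)}\sigma(h(z,t))$ is an exhaustion on
$S'$, and hence on some closed neighborhood $W$ of $S'$. Choose a continuous function
$\chi\colon S\to[0,1]$ with $\chi=0$ on $S'$ and $\chi=1$ outside $W$. Then
$z\mapsto h(z,u\chi(z)\tau(z))$, $u\in[0,1]$, is the homotopy required in (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma \ref{lem:topology} we can make $f$ proper without changing it on $S'$ or near $K$.
By Lemma \ref{lem:complement}, $X$ is Oka and Oka at infinity. So Theorem \ref{th:main2}
with $L=\emptyset$ gives $F$.

For the last assertion, insert the usual general position step into the proof of
Theorem \ref{th:main2}. Let $\psi\colon S\to\C^M$ be an embedding, and let finitely many
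$\omega_l\in\cO(S)$ vanish on $S'$ and generate its ideal sheaf near $A_j$. Near $A_j$
consider the maps
\[
\pi\Bigl(f_j+\sum_l\omega_l\cdot(b_l+B_l\psi)\Bigr),
\]
with small vectors $b_l\in\C^m$ and small $m\times M$ matrices $B_l$. For two distinct
points, not both in $S'$, equality of the values is a condition of codimension $n$ on the
parameters. At a point outside $S'$, failure of injectivity of the differential is a
condition of codimension $n-d+1$. At a point of $S'$ the codimension is at least $n-d+1$ if
$f|_{S'}$ is an immersion, because the differential is injective on the Zariski tangent
space of $S'$ and varies freely on a complement.

Under the respective hypotheses, a generic choice of parameters therefore gives an immersion
or an embedding near $A_j$. Replace $f_j$ by this map, using a small homotopy that is cut off
outside a neighborhood of $A_j$. If the subsequent $\epsilon_i$ are small enough, the limit
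is an immersion or an embedding on $A_{j-1}$ for every $j\ge1$, and hence on $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:domain}]
Let $g_0$ be the given map and $K_0\subset D$ a compact set. Choose a Stein neighborhood $S$
of $A=\overline D$ on which $g_0$ is holomorphic and in which $A$ is a convex section. Let
$L_j$ and $h$ be as in Lemma \ref{lem:topology}, for the map $g_0$ and $S'=\emptyset$. We
construct maps $g_j$, holomorphic near $A$, and compact sets $K_j$ whose interiors exhaust
$D$, such that $g_j(A\setminus\mathring K_j)$ misses $L_j$ and $g_j|_{bA}$ is homotopic to
$h(\cdot,j)|_{bA}$ in $X\setminus L_j$. These conditions hold for $j=0$.

Given $g_j$, its boundary map is also homotopic in $X\setminus L_j$ to $h(\cdot,j+1)|_{bA}$.
Extend this to a homotopy of $g_j$ on $A$ that is stationary near $K_j$ and maps
$A\setminus\mathring K_j$ into $X\setminus L_j$. Call the final map $f$. Then $f(bA)$ misses
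$L_{j+1}$, and the reversed homotopy is admissible for $K_j$, $L_j$ and any $\epsilon_j>0$.
Proposition \ref{prop:lifting} gives a map $g_{j+1}$, holomorphic near $A$, with
\[
|g_{j+1}-g_j|<\epsilon_j\ \text{ on }K_j,\qquad
g_{j+1}(A\setminus\mathring K_j)\cap L_j=\emptyset,
\]
whose boundary map is homotopic to $h(\cdot,j+1)|_{bA}$ in $X\setminus L_{j+1}$. Choose
$K_{j+1}\supset K_j$ so large that $g_{j+1}(A\setminus\mathring K_{j+1})$ misses $L_{j+1}$.

If the $\epsilon_j$ decrease fast enough, the $g_j$ converge on $D$ to a holomorphic map
that is close to $g_0$ on $K_0$ and sends $K_{j+1}\setminus\mathring K_j$ into
$X\setminus L_j$ for every $j$. This map is proper.
\end{proof}

\begin{remark}
\label{rem:necessary}
An Oka type assumption on $X\setminus L$ in Theorem \ref{th:main2} cannot be avoided. Let
$d<n$, and consider a holomorphic map from a neighborhood of a compact convex set
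$K\subset\C^d$ to $X\setminus L$. Its germ along $K$ extends to a proper continuous map
$\C^d\to X$ missing $L$: contract the map to a point, and then follow a ray to infinity in
$X\setminus L$. The conclusion of the theorem thus implies the convex approximation property
of $X\setminus L$ in all source dimensions below $n$.
\end{remark}

\end{document}
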